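# Harnack inequality and $W^{2,1+\varepsilon}$ regularity for the complex Monge–Ampère equation with bounded density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the complex Monge–Ampère equation on a compact Kähler $n$-fold when the density is only bounded between two positive constants. No smallness or continuity is assumed. We prove the complex analogues of the Caffarelli–Gutiérrez Harnack inequality and of the $W^{2,1+\varepsilon}$ estimate of De Philippis–Figalli–Savin and Schmidt. We also prove a $C^{2/n+\varepsilon}$ estimate, in which $2/n$ is optimal. On Kähler surfaces this is the analogue of Caffarelli's $C^{1,\alpha}$ theorem.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge2$, with $\int_X\omega^n=1$. Write $dd^c=i\partial\bar\partial$. We consider
$$
g:=\omega+dd^c\varphi\ge0,\qquad g^n=e^F\omega^n,\qquad |F|\le A,\qquad \int_X\varphi\,\omega^n=0, \tag{1.1}
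$$
and the linearized operator $\Delta_gv=g^{i\bar j}v_{i\bar j}$.

For strictly convex solutions of the real equation $\lambda\le\det D^2u\le\Lambda$ there are three basic theorems:

- the $C^{1,\alpha}$ estimate [Ca];
- the Harnack inequality for the linearized equation [CG];
- the $W^{2,1+\varepsilon}$ estimate [DFS, Sc].

All three rest on the affine normalization of convex sections, which has no counterpart for plurisubharmonic functions. We prove complex versions of them for (1.1).

### Previous results

**Bounded density.** Kołodziej [K2] proved that $\varphi$ is Hölder continuous. For bounded densities, [DD+] gives every exponent below $2/(n+1)$. Hu and Zhou [HuZ] recently obtained every exponent below $2(p-1)/(np)$ for $L^p$ densities, and they report an independent announcement by McCleerey. For (1.1) this gives every exponent below $2/n$. It gives no gradient bound, even for $n=2$.

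**More regular density.** Chen and Cheng [CC] bound $\nabla\varphi$ when $F$ satisfies a square-Dini condition. Li, Wang and Zheng [LWZ] proved the $C^{2,\alpha}$ estimate for $F\in C^\alpha$, and Huang and Zhang [HZ] treated the Dirichlet problem.

**Perturbative results.** Cheng and Xu [CX] proved interior $W^{2,p}$ estimates, and Xu [X] proved a Hölder estimate for the linearized equation. Both require the density to be close to a constant and the potential to be close to a smooth strictly plurisubharmonic function.

To my knowledge, neither a Harnack inequality nor a $W^{2,1}$ estimate was known under (1.1) alone.

### New results

Norms refer to $\omega$, and $C^\gamma$ means $C^{1,\gamma-1}$ when $1<\gamma<2$.

**Theorem A.** There are $\varepsilon,C>0$, depending only on $(X,\omega,A)$, such that every bounded solution of (1.1), with $F$ measurable, satisfies

1. $\|\varphi\|_{W^{2,1+\varepsilon}(X)}\le C$;
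2. $\|\varphi\|_{C^{2/n+\varepsilon}(X)}\le C$. In particular, $\|\varphi\|_{C^{1,\varepsilon}(X)}\le C$ when $n=2$.

Conversely, for every $(X,\omega)$ and every $\gamma\in(2/n,2)$, there is a solution with bounded $F$ that is not in $C^\gamma$.

The next two theorems are a priori estimates. In them $F$ and the other data are smooth, but the constants depend on $F$ only through $A$.

**Theorem B.** Let $U'\Subset U\subset X$ be open sets with $U$ connected, and let $p>n$. There are $\alpha=\alpha(X,\omega,A,p)>0$ and $C=C(X,\omega,A,p,U',U)$ such that every $v\in C^\infty(U)$ satisfies
$$
\|v\|_{C^\alpha(U')}\le C\big(\|v\|_{L^\infty(U)}+\|\Delta_gv\|_{L^p(U)}\big).
$$
If $v\ge0$ and $\Delta_gv=0$ in $U$, then $\sup_{U'}v\le C\inf_{U'}v$.

A scale-invariant Harnack inequality is given in (6.4).

Put $\mu=g^n$. Let $G_x$ be the Green function of $\Delta_g$, normalized by $\int G_x\,d\mu=0$ and $u(x)=\int u\,d\mu-\int G_x\Delta_gu\,d\mu$.

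**Theorem C.** Let $n=2$. There are $\alpha,C>0$, depending only on $(X,\omega,A)$, such that
$$
\|\nabla G_x\|_{L^1}\le C,\qquad \|\nabla G_x-\nabla G_y\|_{L^1}\le C\,d_\omega(x,y)^\alpha .
$$
If $e^F\Delta_gv=\operatorname{div}_\omega Z$ on $X$, then $[v]_{C^\alpha}\le C\|Z\|_\infty$. If $\varphi_0,\varphi_1$ solve (1.1) and $e^{F_1}-e^{F_0}=\operatorname{div}_\omega Z$, then $\|\varphi_1-\varphi_0\|_{C^\alpha}\le C\|Z\|_\infty$.

### Method

The starting point is an idea of Cui, Gu, Le, Wang and Zhou [CGLWZ] for the real equation. They estimate a reference gradient by the intrinsic gradient and the trace of the Hessian. After Cauchy–Schwarz, only the *mass* of the Hessian on a section is needed, and this mass decays with the height of the section. In Kähler notation the pointwise inequality is
$$
|\partial u|^2_{\theta}\le(\operatorname{tr}_\theta\theta')\,|\partial u|^2_{\theta'} . \tag{1.2}
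$$
We use this argument for a Poincaré inequality (§3), for the engulfing property (§4), and on level bands of the Green function, as in [CGLWZ] (§7).

In [CGLWZ], the sections and the decay come from Caffarelli's theory. Here they must be constructed. We replace the sections of height $1/k$ by balls of a metric $g_k$ that has Ricci curvature bounded below and differs from $kg$ by a bounded potential. Two results in §2 let us compare different values of $k$. Neither needs a noncollapsing assumption.

## 2. Kähler metrics with Ricci curvature bounded below

In this section $\theta$ is a Kähler form on $X$ with $\operatorname{Ric}\theta\ge-\kappa\theta$. Constants depend only on $n$, $\kappa$ and the indicated subscripts.

We write $d$, $B(x,r)$ and $V(x,r)$ for distances, balls and their volumes, and $\operatorname{av}_B$ for the average over $B$. The operator $\Delta=\operatorname{tr}_\theta dd^c$ is half the Laplace–Beltrami operator. Radii denoted by $r$ are at least $1$.

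We use the following standard facts [Li, SC].

- **(F1)** *Bishop–Gromov.* $V(x,1)\le C$ and $V(x,r)\le Ce^{Cr}V(x,1)$.
- **(F2)** *Buser.* For $B=B(x,r)$, we have $\operatorname{av}_B|u-\operatorname{av}_Bu|\le C_r\operatorname{av}_B|\nabla u|$.
- **(F3)** *Mean value inequality.* If $u\ge0$ and $\Delta u\ge-\lambda u$ on $B(x,2r)$, then $\sup_{B(x,r)}u\le C_{r,s,\lambda}(\operatorname{av}_{B(x,2r)}u^s)^{1/s}$ for all $s>0$.
- **(F4)** *Cheng–Yau.* If $u$ is harmonic on $B(x,1)$, then $|\nabla u|(x)\le C\operatorname{osc}_{B(x,1)}u$.

The resolvent $R=(1-\Delta)^{-1}=\int_0^\infty e^{-t}e^{t\Delta}dt$ preserves positivity, and satisfies $R1=1$ and $R\Delta=R-I$. Moreover,
$$
\|\nabla Rh\|_\infty\le C\|h\|_\infty,\qquad \|R\operatorname{div}Z\|_\infty\le C\|Z\|_\infty, \tag{2.1}
$$
$$
R\big(d(y,\cdot)\big)(y)\le C, \tag{2.2}
$$
$$
Rh(y)\ge c_r\operatorname{av}_{B(x,r)}h\qquad (h\ge0,\ y\in B(x,r)), \tag{2.3}
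$$
$$
R1_E(y)\le t+C_{r,t}\frac{\operatorname{vol}E}{V(y,1)}\qquad (E\subset B(y,r),\ 0<t<1). \tag{2.4}
$$

To see (2.1), recall the Li–Yau inequality [LY] for the heat kernel $p_t(x,y)$:
$$
|\nabla p_t|^2/p_t\le4\partial_tp_t+C(1+1/t)p_t .
$$
The gradient may be taken in either variable. Integrating in $y$ and using Cauchy–Schwarz gives $\int(|\nabla_xp_t|+|\nabla_yp_t|)\,dy\le C(1+1/t)^{1/2}$, which implies (2.1).

Laplacian comparison gives $\Delta(1+d(y,\cdot)^2)^{1/2}\le C$ in the sense of distributions, which implies (2.2). The Li–Yau lower and upper heat kernel bounds give (2.3) and (2.4). In (2.4), the times below $t$ contribute at most $t$.

The first lemma is in the spirit of the distance distortion estimate of Bamler and Zhang for Ricci flow [BZ].

**Lemma 2.1.** Let $\theta_\tau$ be a smooth family of Kähler forms, parametrized by an interval of length at most $1$, with $\operatorname{Ric}\theta_\tau\ge-\kappa\theta_\tau$. Suppose that, for a constant $a$,
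$$
\dot\theta_\tau=a\theta_\tau+dd^cv_\tau,\qquad |a|+|v_\tau|+|\Delta_\tau v_\tau|\le\Lambda .
$$
Then $d_{\tau}\le C_\Lambda(d_{\tau'}+1)$ for all $\tau,\tau'$.

*Proof.* Suppose $|u|+|\Delta u|\le1$. Since $u=R(u-\Delta u)$, (2.1) gives $|\nabla u|\le C$. Bochner's formula gives
$$
|\nabla^2u|^2\le\Delta|\nabla u|^2-2\operatorname{div}(\Delta u\,\nabla u)+4(\Delta u)^2+\kappa|\nabla u|^2 .
$$
Apply $R$, and use $R\Delta=R-I$ and (2.1). We obtain
$$
R|\nabla^2u|^2\le C. \tag{2.5}
$$

Now fix a smooth $h$ with $|h|\le1$, and put $u=R_\tau h$. Then $|u|+|\Delta_\tau u|\le3$. Differentiating $(1-\Delta_\tau)u=h$ in $\tau$ gives
$$
\dot u=-R_\tau\big(a\Delta_\tau u+\langle dd^cv_\tau,dd^cu\rangle\big).
$$
By Cauchy–Schwarz and (2.5), applied to multiples of $u$ and $v_\tau$,
$$
|\partial_\tau R_\tau h|\le C_\Lambda. \tag{2.6}
$$

Suppose $d_\tau(x,y)>D$. Choose a smooth $h$ with $0\le h\le1$, equal to $1$ on $B_\tau(x,D/3)$ and to $0$ on $B_\tau(y,D/3)$. By (2.2), a large uniform $D$ gives $R_\tau h(x)-R_\tau h(y)\ge1/2$.

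By (2.6), $R_{\tau'}h(x)-R_{\tau'}h(y)\ge1/4$ whenever $|\tau-\tau'|\le c_\Lambda$. Then (2.1) gives $d_{\tau'}(x,y)\ge c$.

So for such $\tau,\tau'$, the inequality $d_{\tau'}(x,y)<c$ implies $d_\tau(x,y)\le D$. Subdividing geodesics, and then the parameter interval, proves the lemma. ∎

**Proposition 2.2 (peak functions).** For $\Lambda,r\ge1$ there is $D=D(n,\kappa,\Lambda,r)\ge r$ with the following property. For each $x\in X$ there is a smooth $b\le0$ such that
$$
\theta+dd^cb>0,\qquad b\ge-2\ \text{ on }B(x,r),\qquad b\le1-\Lambda\ \text{ outside }B(x,D).
$$

*Proof.* We may assume $\kappa=1/2$. Indeed, if $\kappa>1/2$, apply that case to $2\kappa\theta$, $2\kappa\Lambda$ and $\sqrt{2\kappa}\,r$, and divide the result by $2\kappa$.

We shall choose large numbers $D_1$ and $p$, in this order. Put $D_2=r+D_1+4\Lambda p+2$. Take a smooth $\rho:X\to[-2\Lambda,0]$ with
$$
\rho=0\text{ on }B(x,r+D_1),\qquad \rho=-2\Lambda\text{ outside }B(x,D_2),\qquad |\nabla\rho|\le1/p .
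$$

*Step 1: a peak up to a set of small measure.* By the Aubin–Yau theorem [Y], we can solve
$$
\theta_\chi^n=e^{\chi-\rho}\theta^n,\qquad\theta_\chi=\theta+dd^c\chi>0 .
$$
The maximum principle gives $-2\Lambda\le\chi\le0$.

By (F1), fix $L=L(n)$ such that $\int e^{-Ld(x,\cdot)}\theta^n\le CV(x,1)$. Put
$$
h=p\rho-Ld(x,\cdot),\qquad W=e^{h-p\chi},\qquad T_j=\theta_\chi^j\wedge\theta^{n-1-j},\qquad I_j=\int W\theta_\chi^j\wedge\theta^{n-j}.
$$
We integrate by parts, as in the Cherrier-type estimates of [TW], and complete the square:
$$
\begin{aligned}
I_{j+1}-I_j&=\int W\operatorname{Re}\big[i(p\,\partial\chi-\partial h)\wedge\bar\partial\chi\big]\wedge T_j\\
&\ge-\frac1{4p}\int W\,i\partial h\wedge\bar\partial h\wedge T_j\ \ge\ -\frac{(L+1)^2}{4p}I_j .
\end{aligned}
$$
Thus $I_0\le2I_n$ when $p\ge n(L+1)^2$. The equation for $\chi$ and Hölder's inequality give
$$
I_n=\int e^{-Ld(x,\cdot)}e^{(p-1)(\rho-\chi)}\theta^n\le I_0^{1-1/p}\big(CV(x,1)\big)^{1/p}.
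$$
Hence $I_0\le C2^pV(x,1)$. The set $E=\{\chi<-2\}\cap B(x,r+D_1)$ therefore satisfies
$$
\operatorname{vol}E\le Ce^{L(r+D_1)}(2/e^2)^p\,V(x,1). \tag{2.7}
$$

*Step 2: a second equation.* For $0\le\tau\le1/2$, solve
$$
\theta_\tau^n=e^{\psi_\tau-\tau\chi}\theta^n,\qquad \theta_\tau=\theta+dd^c\psi_\tau>0,
$$
and set $b=\psi_{1/2}$. The family is smooth by the implicit function theorem, and $\psi_0=0$. Differentiation gives
$$
\dot\psi_\tau=R_\tau\chi\in[-2\Lambda,0],\qquad |\Delta_\tau\dot\psi_\tau|\le2\Lambda .
$$
In particular, $b\le0$ and $e^{-\Lambda}\le\theta_\tau^n/\theta^n\le e^\Lambda$. Also,
$$
\operatorname{Ric}\theta_\tau=\operatorname{Ric}\theta-\theta_\tau+(1-\tau)\theta+\tau\theta_\chi\ge-\theta_\tau .
$$
Lemma 2.1 gives $d_\tau\le C_\Lambda(d+1)$ and $d\le C_\Lambda(d_\tau+1)$. These constants do not depend on $D_1$ or $p$. By (F1), $V_\tau(y,1)\ge c_{\Lambda,r}V(x,1)$ for $y\in B(x,r)$.

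*Step 3: the lower bound.* Let $y\in B(x,r)$. By (2.2) for $\theta_\tau$, choose $D_1$ so that
$$
R_\tau1_{X\setminus B(y,D_1)}(y)\le\frac1{2\Lambda}.
$$
Next use (2.4) for $\theta_\tau$, with $t=1/(4\Lambda)$, together with (2.7). We can choose $p$ so that
$$
R_\tau1_{E\cap B(y,D_1)}(y)\le\frac1{2\Lambda}.
$$
Outside these two sets $\chi\ge-2$. Hence $R_\tau\chi(y)\ge-4$, and $b(y)=\int_0^{1/2}R_\tau\chi(y)\,d\tau\ge-2$.

*Step 4: the upper bound.* The arithmetic–geometric mean inequality gives
$$
\Delta\chi\ge n\big(e^{(\chi-\rho)/n}-1\big)\ge\chi-\rho .
$$
So $\chi\le R\rho$. In the same way $b\le\frac12R\chi$, and hence $b\le\frac12R^2\rho$.

If $d(x,y)\ge D_2+D_3$, then $\rho\le-2\Lambda+2\Lambda\,d(y,\cdot)/D_3$. Applying (2.2) twice gives $b(y)\le-\Lambda+C\Lambda/D_3$. Take $D_3=C\Lambda$ and $D=D_2+D_3$. ∎

## 3. Regularization and Hessian mass

From now on $F$ is smooth, except where stated in §5. Constants depend only on $(X,\omega,A)$ and the indicated subscripts. Yau's estimate [Y] gives $\|\varphi\|_\infty\le C$.

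For real $k\ge1$, solve
$$
g_k=kg+dd^cw_k>0,\qquad g_k^n=k^ne^{w_k}\omega^n. \tag{3.1}
$$
Up to scaling, this is Berman's regularization [Be]. The maximum principle gives $|w_k|\le A$. A subscript $k$ on $d,B,\operatorname{tr},\Delta,R$ refers to $g_k$.

**Lemma 3.1.** There are uniform $k_0$ and $\kappa$ such that, for $k\ge k_0$,
$$
C^{-1}\omega\le g_k\le Ck^n\omega,\qquad \operatorname{Ric}g_k\ge-\kappa g_k,
$$
$$
\Delta_k\operatorname{tr}_k\omega\ge-C\operatorname{tr}_k\omega,\qquad d_{2k}\le C(d_k+1).
$$

*Proof.* We have $\operatorname{Ric}g_k=\operatorname{Ric}\omega-g_k+kg\ge-g_k-C\omega$. The Chern–Lu inequality gives
$$
\Delta_k\log\operatorname{tr}_k\omega\ge-1-K\operatorname{tr}_k\omega
$$
with $K=K(X,\omega)\ge0$. Put $k_0=K+1$. For $k\ge k_0$ we have $dd^c(w_k+k_0\varphi)\le g_k-k_0\omega$, so
$$
\Delta_k(\log\operatorname{tr}_k\omega-w_k-k_0\varphi)\ge\operatorname{tr}_k\omega-n-1 .
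$$
The maximum principle gives $\operatorname{tr}_k\omega\le C$. Together with (3.1), this proves the first three assertions.

For the last one, differentiate in $\tau=\log k$. Then $\dot g_k=g_k+dd^cv$, where $v=\dot w_k-w_k$. The volume equation gives $\Delta_kv=\dot w_k$, that is, $(1-\Delta_k)v=-w_k$. Hence $|v|\le A$ and $|\Delta_kv|\le2A$, and Lemma 2.1 applies. ∎

Henceforth $k,l,m$ range over $\{2^jk_0:j\ge0\}$. Averages and integrals of functions are taken with respect to $\mu=g^n$. Since $e^{-2A}\le g_k^n/(k^n\mu)\le e^{2A}$, the facts (F2), (F3) and (2.3) remain valid with this convention.

By (F1) and the inclusion $B_k(x,1)\subset B_{2k}(x,C)$, there is a uniform $Q>0$ such that
$$
\mu(B_k(x,r))\le C_r\,\mu(B_k(x,1)),\qquad \mu(B_l(x,1))\ge(k/l)^Q\mu(B_k(x,1))\quad(l\ge k). \tag{3.2}
$$

Apply Proposition 2.2 to $g_k$, and set $u=b+w_k-A$. This gives a *peak function at scale $k$*:
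$$
kg+dd^cu>0,\quad u\le0,\quad u\ge-2-2A\text{ on }B_k(x,r),\quad u\le1-\Lambda\text{ outside }B_k(x,D). \tag{3.3}
$$

**Lemma 3.2 (Hessian mass).** If $T$ is a product of $n-1$ Kähler forms, then
$$
\int_{B_k(x,r)}kg\wedge T\le C\int_{B_k(x,r+1)}g_k\wedge T. \tag{3.4}
$$
Consequently, for $B=B_k(x,r)$ and Lipschitz $f$,
$$
\operatorname{av}_B\operatorname{tr}_kg\le C_r/k,\qquad\operatorname{av}_B\operatorname{tr}_gg_k\le C_rk, \tag{3.5}
$$
$$
\operatorname{av}_B|f-\operatorname{av}_Bf|\le C_r\big(k^{-1}\operatorname{av}_B|\partial f|_g^2\big)^{1/2}. \tag{3.6}
$$

*Proof.* Write $w=w_k$. Let $\eta$ be the $d_k$-Lipschitz cutoff between the two balls, so that $i\partial\eta\wedge\bar\partial\eta\le g_k$. We have
$$
dd^ce^{-w}=e^{-w}(i\partial w\wedge\bar\partial w+kg-g_k).
$$
Integration by parts and Cauchy–Schwarz give
$$
\int\eta^2dd^ce^{-w}\wedge T\le\int e^{-w}\big(\eta^2\,i\partial w\wedge\bar\partial w+i\partial\eta\wedge\bar\partial\eta\big)\wedge T .
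$$
The terms containing $\partial w$ cancel, and (3.4) follows from $|w|\le A$.

Apply (3.4) once to $kg\wedge g_k^{n-1}$, and $n-1$ times to $(kg)^{n-1}\wedge g_k$. With (3.2), this gives (3.5).

Finally, (F2), (1.2) and Cauchy–Schwarz bound the left side of (3.6) by $C_r(\operatorname{av}_B\operatorname{tr}_kg)^{1/2}(\operatorname{av}_B|\partial f|_g^2)^{1/2}$. ∎

## 4. Construction of sections

The central estimate is part (b) of the next lemma: the Hessian masses of $g_k$ are summable over all finer scales.

**Lemma 4.1.**

(a) $d_k\le C(d_l+1)$ for all $l\ge k$.

(b) $\displaystyle\sum_{m\ge k}\operatorname{av}_{B_m(x,r)}\operatorname{tr}_mg_k\le C_r$ for all $x$ and $k$.

*Proof.* Let $u$ be smooth with $\beta=kg+dd^cu\ge0$, and let $m\ge k$. Then
$$
\beta=\tfrac kmg_m+dd^c\big(u-\tfrac kmw_m\big).
$$
Take the trace and apply $R_m$:
$$
0\le R_m\operatorname{tr}_m\beta\le R_mu-u+(n+2A)\,k/m. \tag{4.1}
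$$

(a) Let $u$ be a peak function (3.3) centred at $x$, with $r=1$. By (4.1), $R_l(-u)(x)\le C$, with $C$ independent of $\Lambda$. By (2.3),
$$
\mu\big(B_l(x,2)\setminus B_k(x,D)\big)\le\frac C{\Lambda-1}\,\mu(B_l(x,2)).
$$
Suppose $d_l(x,y)\le1$, and apply this at both $x$ and $y$. The balls $B_l(x,2)$ and $B_l(y,2)$ contain $B_l(x,1)$, and their measures are comparable to its measure. So for a large uniform $\Lambda$, some point of $B_l(x,1)$ lies in $B_k(x,D)\cap B_k(y,D)$. Thus $d_k(x,y)\le2D$. Subdividing geodesics gives (a).

(b) Put $\Pi_{l,m}=R_lR_{l/2}\cdots R_m$ for $m\le l$, and $\Pi_{l,2l}=I$. These operators preserve positivity and constants. Apply $\Pi_{l,2m}$ to (4.1) and sum over $m$. The right side telescopes, so for $j\in\{k,2k\}$ and $l\ge k$,
$$
0\le\sum_{j\le m\le l}\Pi_{l,m}\operatorname{tr}_m\beta\le\Pi_{l,j}u-u+2(n+2A). \tag{4.2}
$$

First take $j=2k$ and let $u$ be a peak function centred at $x$. Then $\Pi_{l,2k}(-u)(x)\le C$, independently of $\Lambda$. For a large uniform $\Lambda$, it follows that $\Pi_{l,2k}1_{B_k(x,D)}(x)\ge1/2$. By (2.3) and (3.2), every $h\ge0$ satisfies
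$$
\Pi_{l,k}h(x)\ge\tfrac12\inf_{B_k(x,D)}R_kh\ge c_r\operatorname{av}_{B_k(x,r)}h .
$$
This holds at every scale $k\le l$.

Now take $j=k$, $u=w_k$ and $\beta=g_k$ in (4.2). Bound the $m$-th term below by the last inequality at scale $m$, and let $l\to\infty$. ∎

By (a), we can fix $r_*\ge1$ such that $B_l(x,1)\subset B_m(x,r_*)$ whenever $m\le l$. We also write $E_mf(y)=\operatorname{av}_{B_m(y,1)}f$.

**Proposition 4.2 (decay).** There is $\epsilon_0\in(0,1)$ such that $\omega\le Ck^{-\epsilon_0}g_k$ for all $k$.

*Proof.* Put $s_k=\sup_X\operatorname{tr}_k\omega\le C$, so that $\omega\le s_kg_k$. Fix $x$ and let $l=2^Nk$. By Lemma 4.1(b), some $m\in[k,l]$ satisfies
$$
\operatorname{av}_{B_m(x,2r_*)}\operatorname{tr}_m\omega\le Cs_k/N .
$$
By Lemma 3.1 and (F3), $\operatorname{tr}_m\omega\le Cs_k/N$ on $B_m(x,r_*)$. Integrating along $g_m$-geodesics from $x$ gives
$$
B_l(x,1)\subset B_m(x,r_*)\subset B_\omega\big(x,C\sqrt{s_k/N}\big).
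$$

For large $N$, the last ball lies in one chart of a fixed finite holomorphic atlas. The real and imaginary parts of the coordinates are $g_l$-harmonic. Their oscillation on $B_l(x,1)$ is at most $C\sqrt{s_k/N}$. By (F4), $\operatorname{tr}_l\omega(x)\le Cs_k/N$.

A large uniform $N$ therefore gives $s_{2^Nk}\le s_k/2$ for all $k$. Iteration finishes the proof. ∎

**Proposition 4.3 (engulfing).** There is a uniform $r_0$ with the following property. For each $r$ there is $M(r)$ such that $B_l(x,r)\subset B_k(x,r_0)$ whenever $l\ge M(r)k$.

*Proof.* Let $l=2^Nk$ and $\rho=d_k(x,\cdot)$. Choose points $x=x_0,\dots,x_J=y$ with $d_l(x_i,x_{i+1})\le1$ and $J\le d_l(x,y)+1$.

Let $k\le m\le l$. Lemma 4.1(a) gives $|E_m\rho-\rho|\le C$. It also shows that $B_m(x_i,1)$ and $B_m(x_{i+1},1)$ lie in $B_m(x_i,r')$ for a uniform $r'$. By (1.2), $|\nabla\rho|^2_{g_m}\le\operatorname{tr}_mg_k$. Applying (F2) to each difference $E_m\rho(x_{i+1})-E_m\rho(x_i)$, we get
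$$
d_k(x,y)\le C+C\sum_{i<J}\big(\operatorname{av}_{B_m(x_i,r')}\operatorname{tr}_mg_k\big)^{1/2}.
$$
Average over the $N+1$ values of $m$. Cauchy–Schwarz and Lemma 4.1(b) give
$$
d_k(x,y)\le C+C\,\frac{d_l(x,y)+1}{\sqrt{N+1}} .
$$
Take $r_0=C+1$. ∎

Enlarge $r_0$ so that it exceeds the diameter of $g_{k_0}$, and define
$$
q(x,y)=\inf\{1/k:\ d_k(x,y)<r_0\}.
$$
Proposition 4.2 and the bound $g_k\le Ck^n\omega$ give
$$
c\,d_\omega^{2/\epsilon_0}\le q\le C\,d_\omega^{2/n}. \tag{4.3}
$$
By Lemma 4.1(a), $q\le1/k$ implies $d_k<r_1$, for a uniform $r_1\ge r_0$. By Proposition 4.3, $d_k<r$ implies $q\le C_r/k$. Hence
$$
q(x,z)\le C\max\{q(x,y),q(y,z)\}.
$$
The metrization lemma for quasi-metrics [He, Proposition 14.5] gives a uniform $a>0$ and a metric $\delta$ with $C^{-1}q^a\le\delta\le Cq^a$. We scale $\delta$ so that $\delta\le1$. By (4.3), it induces the usual topology.

Our **sections** are the balls $S(x,t)=\{y:\delta(x,y)<t\}$. The two implications above show that for $0<t\le10$ there is a scale $k=k(t)$, comparable to $t^{-1/a}$, such that
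$$
S(x,t)\subset B_k(x,r_1),\qquad B_k(x,r)\subset S(x,C_rt)\quad\text{for all }r. \tag{4.4}
$$
By (3.2) and (4.4), $\mu$ is doubling for $\delta$, and $\mu(S(x,t))$ is comparable to $\mu(B_{k(t)}(x,1))$.

## 5. Proof of Theorem A

It suffices to prove the estimates for smooth $F$. Indeed, smoothing $e^F$ by the heat semigroup of $\omega$ preserves its mass and its bounds. The corresponding solutions converge uniformly, by Kołodziej's stability theorem [K1].

### The Sobolev estimate

Put $h=\operatorname{tr}_\omega g$ and $h_k=\operatorname{tr}_\omega g_k$. Let $B$, $B'$ and $B''$ be the $g_k$-balls centred at $x$ with radii $r_1$, $r_1+1$ and $2r_1+2$. By (3.4) with $T=\omega^{n-1}$,
$$
k\operatorname{av}_Bh\le C\sup_{B'}h_k. \tag{5.1}
$$
We claim that
$$
\sup_{B'}h_k\le C\big(\operatorname{av}_{B''}h_k^{1/3}\big)^3. \tag{5.2}
$$

For bounded $k$ this follows from Lemma 3.1. For large $k$, the ball $B''$ lies in a chart of the fixed atlas, by Proposition 4.2. Let $\zeta_j$ be the wedge product of all the coordinate differentials except $dz^j$. Up to a dimensional factor,
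$$
H:=\sum_j|\zeta_j|^2_{g_k}=\frac{\sum_j(g_k)_{j\bar j}}{\det g_k}.
$$
By (3.1), $H$ is comparable to $k^{-n}h_k$. The Bochner formula for holomorphic $(n-1,0)$-forms involves only the Ricci curvature, and gives $\Delta_kH\ge-(n-1)\kappa H$. So (F3) proves (5.2).

We have $h_k\le h\operatorname{tr}_gg_k$ pointwise. Hölder's inequality and (3.5) give
$$
\big(\operatorname{av}_{B''}h_k^{1/3}\big)^3\le\big(\operatorname{av}_{B''}h^{1/2}\big)^2\operatorname{av}_{B''}\operatorname{tr}_gg_k\le Ck\big(\operatorname{av}_{B''}h^{1/2}\big)^2 .
$$
Combining this with (5.1), (5.2) and (4.4), we obtain, for all sections,
$$
\operatorname{av}_{S(x,t)}h\le C\big(\operatorname{av}_{S(x,Ct)}h^{1/2}\big)^2 .
$$

We now use Gehring's lemma for doubling metric measure spaces [BB, Theorem 3.22]. It states that if $(\operatorname{av}_Sf^2)^{1/2}\le C\operatorname{av}_{CS}f$ for all balls $S$, then the $L^{2+2\varepsilon}$ mean of $f$ on each ball is bounded by a multiple of its $L^2$ mean on a dilate. The multiple and $\varepsilon>0$ depend only on $C$ and the doubling constant.

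Apply it to $f=h^{1/2}$ and $S=X$. Since $\int h\,\omega^n=n$, we get
$$
\|n+\Delta_\omega\varphi\|_{L^{1+\varepsilon}}=\|h\|_{L^{1+\varepsilon}}\le C. \tag{5.3}
$$
The Calderón–Zygmund estimate proves part 1.

### The Hölder estimate

The eigenvalues of $g_k$ relative to $\omega$ are at least $ck^{\epsilon_0}$, and their product is at most $Ck^n$. Thus
$$
g_k\le Ck^{n'}\omega,\qquad n'=n-(n-1)\epsilon_0\in(1,n).
$$
Put $\varphi_k=\varphi+w_k/k$, so that $\omega+dd^c\varphi_k=g_k/k$. Then
$$
|\varphi_{2k}-\varphi_k|\le Ck^{-1},\qquad|\Delta_\omega(\varphi_{2k}-\varphi_k)|\le Ck^{n'-1}.
$$
Interior estimates for $\Delta_\omega$, on balls of radius $ck^{-n'/2}$, give
$$
\|\varphi_{2k}-\varphi_k\|_{C^\gamma}\le C_\gamma k^{-1+n'\gamma/2}\qquad(0<\gamma<2,\ \gamma\ne1).
$$
These bounds are summable when $\gamma<2/n'$. Also, $\varphi_{k_0}$ and its Laplacian are bounded, and $\varphi_k\to\varphi$ uniformly. Since $2/n'>2/n$, part 2 follows after decreasing $\varepsilon$.

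### Sharpness

We use the standard weighted Kähler cone on $\mathbb C^n$. Choose $a_j>0$ with $\sum a_j=n$, $a_1>1$ and $2/a_1<\gamma$. Define $u(0)=0$, and define $u(z)>0$ for $z\neq0$ by
$$
\sum_j|z_j|^2u^{-a_j}=1 .
$$
Put $t=\log u$ and $\xi_j=dz_j-a_jz_j\partial t$. Applying $dd^c$ to the defining equation gives
$$
\Big(\sum_ja_j|z_j|^2u^{-a_j}\Big)dd^ct=\sum_ju^{-a_j}\,i\xi_j\wedge\bar\xi_j .
$$
The forms $\xi_j$ and $\partial t$ have no common nonzero null vector. Hence $dd^cu=u(dd^ct+i\partial t\wedge\bar\partial t)>0$ away from $0$.

The dilation $z_j\mapsto s^{a_j/2}z_j$ multiplies $u$ by $s$. Since $\sum a_j=n$, it leaves $\det(u_{i\bar j})$ unchanged. So this determinant lies between two positive constants on $\mathbb C^n\setminus\{0\}$.

In a small coordinate ball of $X$, write $\omega=dd^c\phi$, with $\phi(0)=0$ and $\phi\ge c|z|^2$. For small $\eta>0$, let $\Phi$ be a regularized maximum of $\phi$ and $\eta(1+u)$. We can arrange that $\Phi=\phi$ near the boundary and $\Phi=\eta(1+u)$ near $0$. Away from $0$, the function $\Phi$ is smooth and strictly plurisubharmonic.

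Extend $\Phi-\phi$ by zero and subtract its mean. A bounded potential puts no Monge–Ampère mass at a point, so the result solves (1.1) with bounded $F$. It is not in $C^\gamma$, because $u(z_1,0,\dots,0)=|z_1|^{2/a_1}$. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** Let $u$ be smooth on $B_k(x,r)$, with $\Delta_gu\ge-(n+1)k$ and $\sup u\ge1$. Suppose $\{u>0\}\Subset B_k(x,r)$. Then $\mu(\{u>0\})\ge c_r\,\mu(B_k(x,1))$.

*Proof.* Put $V=\mu(B_k(x,1))$. For Lipschitz $f$, (3.2) and (3.6) give
$$
|E_mf(y)-E_{2m}f(y)|^2\le Cm^{-1}\operatorname{av}_{B_m(y,r_*)}|\partial f|_g^2 .
$$
Integrate in $y$, using Fubini and (3.2), and sum the $L^2$ norms over $m\ge l$. Since $E_mf\to f$ by Proposition 4.2,
$$
\|f-E_lf\|_2^2\le Cl^{-1}\int|\partial f|_g^2 .
$$

Suppose $f$ vanishes outside a subset of $B_k(x,r)$ of measure $\vartheta V>0$. If $E_lf(y)\ne0$ and $l\ge k$, then $y\in B_k(x,r+r_*)$. Thus $\mu(B_l(y,1))\ge c_r(k/l)^QV$. Cauchy–Schwarz and Fubini give
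$$
\|E_lf\|_2^2\le C_r\vartheta(l/k)^Q\|f\|_2^2 .
$$
When $\vartheta$ is small, choose the largest $l$ for which this coefficient is at most $1/4$. We obtain the Faber–Krahn inequality
$$
\int f^2\le C_rk^{-1}\vartheta^{1/Q}\int|\partial f|_g^2. \tag{6.1}
$$

For $s\ge0$, put $f=(u-s)_+$, extended by zero. Let $Y(s)=V^{-1}\int f$ and $\vartheta(s)=V^{-1}\mu(\{u>s\})$, so that $Y'=-\vartheta$ almost everywhere. We may assume that $\vartheta(0)$ is small enough for (6.1).

Testing the differential inequality with $f$ gives $\int|\partial f|_g^2\le(n+1)k\int f$. Also $(\int f)^2\le\vartheta V\int f^2$. With (6.1), these yield
$$
Y\le C_r(-Y')^{1+1/Q}.
$$
Integrating, we get $1\le\sup u\le C_rY(0)^{1/(Q+1)}\le C_r\vartheta(0)^{1/Q}$. ∎

**Lemma 6.2.** There is a uniform $r_2$ with the following property. Let $v\ge0$ and $\Delta_gv\le H$ on $B_k(x,r_2)$, where $H>0$ is a constant. Then $\tilde v=v+H/k$ satisfies
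$$
\operatorname{av}_{B_k(x,r_1)}\log\tilde v\le\log\inf_{B_k(x,r_1)}\tilde v+C .
$$

*Proof.* Normalize the infimum to be $1$. Then $\Delta_g\tilde v\le H\le\min\{k,k\tilde v\}$.

Take the peak function (3.3) with $r=r_1$ and $\Lambda=6+2A$, and add $4+2A$. The resulting function $u$ satisfies
$$
\Delta_gu\ge-nk,\quad u\le C,\quad u\ge2\text{ on }B_k(x,r_1),\quad u\le-1\text{ outside }B:=B_k(x,D). \tag{6.2}
$$
Put $r_2=D+2$. Lemma 6.1, applied to $u-\tilde v$, shows that $\tilde v\le C$ on a subset of $B$ of measure at least $c\mu(B)$.

The function $f=\log\tilde v$ satisfies $|\partial f|_g^2\le k-\Delta_gf$. Let $\eta$ be the $d_k$-Lipschitz cutoff between $B$ and $B_k(x,D+1)$. Then $|\partial\eta|_g^2\le\operatorname{tr}_gg_k$, so (3.5) gives
$$
\int\eta^2|\partial f|_g^2\le2k\int\eta^2+4\int|\partial\eta|_g^2\le Ck\,\mu(B).
$$
By (3.6), $\operatorname{av}_B|f-\operatorname{av}_Bf|\le C$. Since $f\le C$ on a fixed proportion of $B$, we get $\operatorname{av}_Bf\le C$. Hence $\operatorname{av}_Bf_+\le C$, and (3.2) finishes the proof. ∎

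The remaining iteration is the classical one of Krylov and Safonov. By (4.4) and doubling, Lemma 6.2 gives uniform constants $\sigma\ge4$ and $c\in(0,1)$ for which the following holds when $t\le5$.

> **(W)** Suppose $v\ge0$ and $\Delta_gv\le H$ on $S(x,\sigma t)$. If $v\ge\lambda$ on at least half the measure of $S(x,t)$, then $\inf_{S(x,2t)}v\ge c\lambda-CHt^{1/a}$.

**Oscillation decay.** Suppose $|\Delta_gv|\le H$. Apply (W) to either $v-\inf v$ or $\sup v-v$, with the extrema taken over $S(x,\sigma t)$. This gives
$$
\operatorname{osc}_{S(x,t)}v\le(1-c/2)\operatorname{osc}_{S(x,\sigma t)}v+CHt^{1/a}.
$$
By iteration there is $\beta_0>0$ such that
$$
\operatorname{osc}_{S(x,s)}v\le C(s/t)^{\beta_0}\big(\operatorname{osc}_{S(x,t)}v+Ht^{1/a}\big),\qquad0<s\le t\le1. \tag{6.3}
$$

**Harnack inequality on sections.** Let $t\le1$. Suppose $v\ge0$ and $|\Delta_gv|\le H$ on $S(x,6\sigma t)$. We claim that
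$$
\sup_{S(x,t)}v\le CI,\qquad\text{where } I=\inf_{S(x,t)}v+Ht^{1/a}. \tag{6.4}
$$

Let $y\in S(x,2t)$ and $s\le t$. Apply (W) at $y$ with each of the radii $s,2s,4s,\dots$ that is less than $4t$. Since $S(y,4t)\supset S(x,t)$, there is a uniform $P>0$ such that
$$
\inf_{S(y,s)}v\le C(t/s)^PI. \tag{6.5}
$$

Choose $y\in S(x,2t)$ maximizing $(2t-\delta(x,y))^Pv(y)$, and put $2s=2t-\delta(x,y)$. Then $v\le2^Pv(y)$ on $S(y,s)$. By (6.3), there is a uniform $c'>0$ such that $v\ge v(y)/2-I$ on $S(y,c's)$. Now (6.5) gives $v(y)\le C(t/s)^PI$. Therefore
$$
\sup_{S(x,t)}v\le(2s/t)^Pv(y)\le CI,
$$
which is (6.4).

**Conclusion.** By (4.3), $\delta$ lies between uniform multiples of two fixed powers of $d_\omega$. So (6.4) and a chain of small $\omega$-balls give the Harnack inequality of Theorem B. Likewise, (6.3) gives the Hölder estimate when $p=\infty$.

For finite $p$ we use the known Green function bounds [GPS, GT], recalled in this form in [LWZ, §2]:
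$$
G_x\ge-C,\qquad\|G_x\|_{L^s}\le C_s\quad\Big(1\le s<\frac n{n-1}\Big). \tag{6.6}
$$
For smooth $f$, the function $v_f(x)=\int G_xf\,d\mu$ satisfies $\Delta_gv_f=\int f\,d\mu-f$ and $\|v_f\|_\infty\le C\|f\|_\infty$. The case $p=\infty$ and duality give
$$
\|G_x-G_y\|_{L^1}\le C\,d_\omega(x,y)^{\alpha_0} \tag{6.7}
$$
for some $\alpha_0>0$. Interpolating with (6.6), we get $\|v_f\|_{C^\alpha}\le C_p\|f\|_{L^p}$ for $p>n$, with $\alpha$ depending on $p$.

Finally, take $f=\eta\Delta_gv$, where $\eta\in C_c^\infty(U)$ equals $1$ on a fixed neighbourhood of $\overline{U'}$. There $v+v_f$ has constant Laplacian $\int f\,d\mu$, so the case $p=\infty$ applies to it. ∎

## 7. Proof of Theorem C

We can now carry out the level-band argument of [CGLWZ]. Let $n=2$, and let $\nu=g\wedge\omega$ be the Hessian measure.

**Hessian mass on sections.** By (3.4), Proposition 4.2 and (F1),
$$
\nu(B_k(x,r_1))\le\frac Ck\int_{B_k(x,r_1+1)}g_k\wedge\omega\le Ck^{-1-\epsilon_0}.
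$$
Thus
$$
\nu(S(x,t))\le Ct^{(1+\epsilon_0)/a}. \tag{7.1}
$$

**Localization of superlevel sets.** Let $u$ and $B$ be as in (6.2). Choose a smooth convex $\xi$ with $\xi(s)=0$ for $s\le-1$ and $\xi(s)=s$ for $s\ge1$. Then $\Delta_g\xi(u)\ge-2k1_B$. For $p>2$, (6.6) gives
$$
2\le\xi(u(x))=\int\xi(u)\,d\mu-\int(G_x+C)\Delta_g\xi(u)\,d\mu\le C_pk\,\mu(B)^{1/p}.
$$
Hence $\mu(S(x,t))\ge c_pt^{p/a}$ for all $x$ and all $t\le1$.

For $y\ne x$, apply (6.4) to $G_x+C$, with centre $y$ and $t=\delta(x,y)/(6\sigma)$. By (6.6), for $1<s<2$,
$$
|G_x(y)|\le C_s\,\mu(S(y,t))^{-1/s}\le C_{p,s}\,\delta(x,y)^{-p/(sa)} .
$$
Choose $p$ and $s$ with $p/s=1+\epsilon_0/2$. The superlevel sets of $|G_x|$ then lie in small sections centred at $x$. By (7.1),
$$
\nu(\{|G_x|>\lambda\})\le C\min\{1,\lambda^{-1-\epsilon_1}\},\qquad1+\epsilon_1=\frac{1+\epsilon_0}{1+\epsilon_0/2}. \tag{7.2}
$$

**Summation over bands.** Let $\Gamma=G_x-G_y$, with $x\neq y$. Its truncation at the levels $\pm\lambda$ equals $\lambda$ near $x$ and $-\lambda$ near $y$. Testing the equation for $\Gamma$ with this truncation gives
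$$
\int_{\{|\Gamma|<\lambda\}}|\partial\Gamma|_g^2\,d\mu=2\lambda .
$$
Apply (1.2) and Cauchy–Schwarz on each band $\{\lambda<|\Gamma|\le2\lambda\}$:
$$
\int_X|\partial\Gamma|_\omega\,d\mu\le C\sum_{\lambda\in2^{\mathbb Z}}\big(\lambda\,\nu(\{|\Gamma|>\lambda\})\big)^{1/2}. \tag{7.3}
$$

The bound (7.2) also holds for $\Gamma$. In addition, (5.3), (6.7) and Hölder's inequality give
$$
\nu(\{|\Gamma|>\lambda\})\le C\big(d_\omega(x,y)^{\alpha_0}/\lambda\big)^{\varepsilon/(1+\varepsilon)} .
$$
Take a geometric mean of the two bounds, with a small weight on the second. Then the series (7.3) converges at both ends, and its sum is at most $Cd_\omega(x,y)^\alpha$ for some $\alpha>0$.

Since $\int G_y\,d\mu(y)=0$, averaging in $y$ also gives $\|\nabla G_x\|_{L^1}\le C$.

**Consequences.** If $e^F\Delta_gv=\operatorname{div}_\omega Z$, then
$$
v(x)-v(y)=\int_X\langle\nabla\Gamma,Z\rangle_\omega\,\omega^2 .
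$$
This proves the Hölder estimate for $v$.

For stability we follow [CGLWZ]. Let $\varphi_\tau$ solve (1.1) with density $(1-\tau)e^{F_0}+\tau e^{F_1}$. This density lies between $e^{-A}$ and $e^A$. The derivative $\dot\varphi_\tau$ has mean zero and solves the linearized equation with right side $\operatorname{div}_\omega Z$. Hence $\|\dot\varphi_\tau\|_{C^\alpha}\le C\|Z\|_\infty$. Integrating over $\tau\in[0,1]$ completes the proof. ∎
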